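\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fD}{\mathfrak D}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\title{Large deviations of local eigenvalue statistics of Wigner matrices}
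\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the microscopic arrangement of the eigenvalues of an $N\times N$ Wigner matrix, averaged over a mesoscopic window containing about $n$ eigenvalues. For real symmetric and complex Hermitian matrices with arbitrary sub-Gaussian entries, and for $(\log N)^A\le n\le N/(\log N)^A$, we prove that this empirical field satisfies a large deviation principle at speed $n$. The rate function is the free energy of the one-dimensional log-gas and does not depend on the law of the entries. Thus Wigner--Dyson--Mehta universality extends to events of exponentially small probability, even for random sign matrices. In particular, the empirical gap distribution follows the Gaudin--Mehta law outside an event of probability $e^{-cn}$, and the best exponent is universal.
\end{abstract}
\maketitle

\section{Introduction}
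This paper concerns the exponentially unlikely values, as $N\to\infty$, of the averages
\begin{equation}\label{avg}
\frac1n\int_0^n\cO(\theta_yX_N)\,dy,\qquad X_N:=\sum_{k=1}^N\delta_{x_k},\qquad x_k:=N\rho\,(\lambda_k-E).
\end{equation}
Here $\lambda_1\le\dots\le\lambda_N$ are the eigenvalues of a Wigner matrix, $E\in(-2,2)$ is fixed, and $\rho=\rho_{\rm sc}(E)$ with $\rho_{\rm sc}(x)=\frac1{2\pi}\sqrt{4-x^2}$. The map $\theta_y$ translates a point configuration by $-y$, and $\cO$ is a function of configurations. The points $x_k$ have mean spacing one near the origin, so the window $[0,n]$ is \emph{mesoscopic} when $1\ll n\ll N$.

If $\cO$ is linear, \eqref{avg} is a mesoscopic linear statistic. Lodhia and Simm \cite{LoSi} proved a central limit theorem for such statistics with a smooth window and $n\gg N^{2/3}$. He and Knowles \cite{HK} extended it to $N^\epsilon\le n\le N^{1-\epsilon}$, and Landon and Sosoe \cite{LaSo} treated bulk test functions of almost optimal regularity for smooth entries. These results say that the small fluctuations of the eigenvalue density are those of a logarithmic gas. Nonlinear observables, such as the number of large gaps, also see how the eigenvalues are arranged at the scale of their spacing. We show that the log-gas governs all such observables, down to their large deviations.

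\begin{definition}\label{def:wig}
Let $\beta\in\{1,2\}$. Let $W$ be an $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrix whose entries $W_{ij}$, $i\le j$, are independent and centered. For $i<j$ assume $\E|W_{ij}|^2=1$, and also $\E W_{ij}^2=0$ if $\beta=2$. Assume that $\E\exp(c_0|W_{ij}|^2)\le2$ for all $i,j$ and some $c_0>0$ independent of $N$. The laws of the entries may depend on $i,j,N$. We call $H=N^{-1/2}W$ a \emph{Wigner matrix}. The \emph{Gaussian ensemble} (GOE or GUE) has Gaussian entries with $\E W_{ii}^2=2/\beta$.
\end{definition}

Give the space of locally finite point configurations on $\R$, with multiplicities, the vague topology. Give the space of \emph{point processes}, that is, of probability measures on configurations, the weak topology. All the averages \eqref{avg} are encoded in the \emph{empirical field}
\[
\cP_N:=\frac1n\int_0^n\delta_{\theta_yX_N}\,dy .
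\]
We write $P(\cO)$ for $\int\cO\,dP$. Let $I_\beta$ be the free energy of the infinite log-gas, normalized to have minimum zero (see Section \ref{se:free}). Its only zero is the process $\Sine$ of intensity one.

\begin{theorem}\label{th:main}
There is an absolute constant $A$ with the following property. Let $H$ be a Wigner matrix, let $E\in(-2,2)$, and let $n=n_N$ be integers with
\begin{equation}\label{range}
(\log N)^A\le n\le N/(\log N)^A .
\end{equation}
Then $\cP_N$ satisfies the large deviation principle at speed $n$ with good rate function $I_\beta$. That is, for every Borel set $\mathcal B$ of point processes,
\[
-\inf_{\mathcal B^\circ}I_\beta\le\liminf_{N\to\infty}\frac1n\log\Pb(\cP_N\in\mathcal B)\le\limsup_{N\to\infty}\frac1n\log\Pb(\cP_N\in\mathcal B)\le-\inf_{\overline{\mathcal B}}I_\beta .
\]
\end{theorem}

No smoothness or moment matching is assumed, and the range includes $n=\lfloor N^\gamma\rfloor$ for every $0<\gamma<1$. For example, a real symmetric matrix of random signs shows GUE statistics throughout the window with probability about $\exp(-nI_1(\mathrm{Sine}_2))$, and $0<I_1(\mathrm{Sine}_2)<\infty$.

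\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{th:main} the following hold.
\begin{enumerate}
\item[(i)] For every bounded continuous $\cO$,
\[
\lim_{N\to\infty}\frac1n\log\E\exp\int_0^n\cO(\theta_yX_N)\,dy=\sup_P\big(P(\cO)-I_\beta(P)\big).
\]
For every $\epsilon>0$ there is $c=c(\beta,\cO,\epsilon)>0$ such that $\Pb(|\cP_N(\cO)-\Sine(\cO)|>\epsilon)\le e^{-cn}$ for large $N$.
\item[(ii)] For every $a>0$, the proportion $n^{-1}\#\{k:x_k\in[0,n],\ x_{k+1}-x_k>a\}$ satisfies a large deviation principle at speed $n$. Its good rate function depends only on $\beta$ and $a$, and vanishes only at the $\Sine$ (Gaudin--Mehta) value.
\end{enumerate}
\end{corollary}

The typical behaviour of local statistics is the subject of the Wigner--Dyson--Mehta conjecture, proved in its various forms in \cite{ESY11,TV,EY,BEYY}. Convergence of the empirical gap distribution is studied in \cite{SV}. Bourgade and Huang \cite{BH} recently gave a new proof of bulk universality through loop equations. The quantitative versions known to us, such as \cite{Bou,Zh}, have errors that are powers of $N$. They give no information on events of probability $e^{-cn}$. The same limitation applies to moderate deviation results based on moment matching, such as \cite{DE}. Our proof does not use any of these universality theorems.

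Universality of exponentially small probabilities is not automatic. The rate function of the largest eigenvalue depends on the entries even within the sub-Gaussian class \cite{CDG}. For the global spectral measure, the Gaussian large deviations \cite{BG} and those for heavier tails \cite{BC} occur at different speeds.

We do not treat windows with $n$ comparable to $N$, or with $n$ below a power of $\log N$. The upper restriction in \eqref{range} comes from an error of relative size $(n/N)^{1/2}$, up to logarithms, in Section \ref{se:cont}.

\subsection{The free energy of the log-gas}\label{se:free}
For a stationary point process $P$, let $\mathrm{ent}(P)$ be its specific relative entropy with respect to the Poisson process of intensity one. Let $\mathbb W(P)$ be its renormalized logarithmic energy in a neutralizing background of density one. Both are as defined by Lebl\'e and Serfaty \cite{LS}. Set
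\[
\mathcal F_\beta:=\frac\beta2\,\mathbb W+\mathrm{ent},\qquad I_\beta:=\mathcal F_\beta-\min\mathcal F_\beta,
\]
with $I_\beta=\infty$ on non-stationary processes. The closest earlier result is their large deviation principle for log-gases, which rests on the explicit joint density of the particles. We use it only for the Gaussian ensemble.

\begin{theorem}[Lebl\'e--Serfaty \cite{LS}; Erbar--Huesmann--Lebl\'e \cite{EHL}]\label{th:LS}
The function $I_\beta$ is convex, has compact level sets, and vanishes only at $\Sine$. For the Gaussian ensemble put $X_{N,x}=\sum_k\delta_{N\rho_{\rm sc}(x)(\lambda_k-x)}$. The tagged field $\frac14\int_{-2}^2\delta_{(x,X_{N,x})}\,dx$ satisfies the large deviation principle at speed $N$, in the space of tagged point processes whose tag is uniform on $(-2,2)$. Its good rate function is
\[
\bar P\longmapsto\int_{-2}^2\rho_{\rm sc}(x)\,I_\beta(\bar P^x)\,dx,
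\]
where $\bar P^x$ is the law of the configuration given the tag $x$.
\end{theorem}

In the main theorem of \cite{LS} the points are dilated by $N$ instead of $N\rho_{\rm sc}(x)$. The form above follows from the scaling relations given there: the free energy at density $\varrho$ equals $\varrho\,\mathcal F_\beta$ of the unfolded process, plus a constant depending only on $\varrho$. Uniqueness of the minimizer is from \cite{EHL}.

\subsection{Strategy of the proof}
As in the dynamical approach to universality \cite{ESY11}, we add a small Gaussian component and then let Dyson Brownian motion relax. The usual inputs, eigenvalue rigidity and delocalization with logarithmic losses, fail on events much more likely than $e^{-n}$. Each step therefore needs a different argument.

First we follow exponential moments along the Ornstein--Uhlenbeck flow, as Bourgade and Yau \cite{BY} did for ordinary expectations. On the probability scale $e^{-n}$ an eigenvector can have some large coordinates, but we show that they carry only a fraction $n/N$ of its mass, up to logarithms. This allows a flow time $T/N$ with $T\gg1$ at a cost $e^{o(n)}$.

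Second we drive two Dyson Brownian motions with the same noise, following \cite{BEYY}. We measure their distance by the $\ell^1$ norm of the difference of their \emph{gap sequences}. Monotonicity of the gap process is known from work of Tsai \cite{Tsai}; see also \cite{AH}. We prove that the $\ell^1$ distance is dissipated at a definite rate, because discrepancies of opposite sign annihilate. The idea of annihilating discrepancies comes from Liggett's coupling of exclusion processes \cite{Lig}. Our estimate holds path by path, so it remains valid on rare events. It only requires the density to be correct in most of the window. We prove this by an exponential tilt, under which interlacing bounds the change in the law of each row.

Sections \ref{se:cont} and \ref{se:relax} carry out these two steps. Section \ref{se:proof} proves the theorem and its corollary. The Appendix contains the concentration estimates.

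\medskip\noindent\textbf{Notation.}
A \emph{local observable} is a function $\cO(X)=\phi(\int f_1\,dX,\dots,\int f_p\,dX)$, where the $f_r\in C_c^\infty(\R)$ are real and $\phi$ is smooth and bounded with bounded derivatives. A \emph{test functional} is $\Psi(P)=\psi(P(\cO_1),\dots,P(\cO_q))$, where the $\cO_r$ are local observables and $\psi$ is of the same kind as $\phi$. Fix one, and put
\[
\fp(H):=\frac1n\log\E\,e^{n\Psi(\cP_N)} .
\]
We work in two settings.
\begin{itemize}
\item[(W)] $H$ is a Wigner matrix and \eqref{range} holds.
\item[(G)] $H$ is the Gaussian ensemble, $E=0$, $n/N\to0$ and $N\le n\log n$.
\end{itemize}
Constants $c,C$ may depend on $E,c_0,\Psi$. We write $a\lesssim b$ for $a\le Cb$, and $a\prec b$ for $a\le C(\log N)^{C_0}b$ with $C_0$ absolute. The constant $A$ is large compared with the finitely many exponents $C_0$ that occur. An event is \emph{overwhelming} if, for every $K$, its complement has probability at most $e^{-Kn}$ for large $N$. A random variable $\xi$ is \emph{negligible} if $\{|\xi|\le\epsilon n\}$ is overwhelming for every $\epsilon>0$. All estimates are uniform over Wigner matrices with a given $c_0$.

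Let $G(z)=(H-z)^{-1}$ and $s_N=N^{-1}\tr G$, and let $s$ be the Stieltjes transform of $\rho_{\rm sc}$. A superscript $(S)$ or $(i)$ means that the rows and columns in $S$ or $\{i\}$ have been removed; traces are still normalized by $N$. The matrix $\mathsf H:=N\rho(H-E)$ has eigenvalues $x_k$ and orthonormal eigenvectors $u_k$. For $\im w>0$ put $z_w=E+w/(N\rho)$ and
\[
m_i(w):=N\sum_k\frac{|u_k(i)|^2}{|x_k-w|},\qquad m(w):=\frac1N\sum_im_i(w)=\sum_k\frac1{|x_k-w|}.
\]
Thus $|G_{ii}(z_w)|\le\rho\,m_i(w)$. Finally, $L:=(\log N)^5$.

\section{Adding a Gaussian component}\label{se:cont}
Let $H_t:=e^{-t/2}H+\sqrt{1-e^{-t}}\,H^{\rm G}$, where $H^{\rm G}$ is an independent Gaussian ensemble. After decreasing $c_0$, every $H_t$ is a Wigner matrix with the same constant. Put
\begin{equation}\label{T}
T:=\min(n,N/n)^{1/4}.
\end{equation}
This section is devoted to the following comparison.

\begin{proposition}\label{prop:cont}
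In setting \emph{(W)}, $\fp(H_t)-\fp(H)\to0$ uniformly for $0\le t\le T(\log N)/N$.
\end{proposition}

\subsection{Delocalization on rare events}
\begin{lemma}\label{le:flat}
In setting \emph{(W)}, the following hold with probability at least $1-\exp(-cn\log^2N)$, simultaneously for all $1\le\ell\le n$.
\begin{enumerate}
\item[(a)] For each $i$ and each $\ell$-separated set $\Gamma\subset[-n,2n]$, we have $\sum_{y\in\Gamma}m_i(y+\ii\ell)\le Ln/\ell$.
\item[(b)] For $w\in[-n,2n]+\ii\ell$, let $S(w)=\{i:m_i(w)>L(1+m(w))\}$. Then
\[
\sum_{i\in S(w)}m_i(w)\le Ln\,(1+m(w)).
\]
\item[(c)] If $Y=\sum_k\varphi_ku_ku_k^*$ with real $|\varphi_k|\le n^2/(n^2+x_k^2)$, then for each $i$,
\[
\sum_j|Y_{ij}|^2\,\one\big(|Y_{ij}|^2>Ln/N^2\big)\le Ln^2/N^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_*=n\log^2N$. Lemma \ref{le:law}, with $b=0$ and a small fixed $\epsilon$, shows that with the stated probability
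\[
\im s_N(E+\ii r)\ge c,\qquad \max_i|G_{ii}(E+\ii r)|\le2\qquad\text{for }n_*/(N\rho)\le r\le1 .
\]
The second bound gives
\begin{equation}\label{mass}
N\sum_k|u_k(i)|^2\one(|x_k|\le v)\lesssim v\qquad\text{for all }i\text{ and all }v\ge n_* .
\end{equation}
Let $K=n_*^2(n_*^2+\mathsf H^2)^{-1}$. We claim that, with the stated probability, its principal submatrices satisfy
\begin{equation}\label{rip}
\|K_{SS}\|\lesssim\frac{n_*+|S|\log N}N\qquad\text{for all }S\subset\{1,\dots,N\}.
\end{equation}
Let $|S|=k$ and $r=(n_*+C_1k\log N)/(N\rho)$, with $C_1$ large. We may assume $r\le1$, since $\|K\|\le1$. At $z=E+\ii r$, Schur's formula reads
\[
(G_{SS})^{-1}=H_{SS}-z-B^*G^{(S)}B,\qquad B=H_{S^cS}.
\]
By interlacing, $\sigma:=\im s_N^{(S)}(z)\ge\im s_N(z)-Ck/(Nr)\ge c$. For a fixed unit vector $v$, the vector $\sqrt NBv$ has independent, centered, sub-Gaussian coordinates of variance one, and is independent of $H^{(S)}$. By \eqref{hw2}, $\langle Bv,\im G^{(S)}Bv\rangle$ is within $\epsilon(1+\sigma)$ of $\sigma$, except with probability $Ce^{-c\epsilon^2Nr}$. Take a union bound over a $1/4$-net of at most $9^{2k}$ unit vectors, over the at most $N^k$ sets $S$, and over $k$. For $\epsilon$ small and $C_1$ large, the total failure probability is at most $e^{-cn_*}$. Outside this event $B^*\im G^{(S)}B\ge c$, and hence $\|G_{SS}\|\le C$. Since $K\le r\im G(E+\ii r)$, this proves \eqref{rip}.

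The sum $\sum_{y\in\Gamma}|x-y-\ii\ell|^{-1}$ is $O(\ell^{-1}\log N)$ for all $x$, and $O(n/(\ell|x|))$ for $|x|\ge n_*$. Together with \eqref{mass}, this gives (a).

For (b), the eigenvalues with $|x_k|>n_*$ contribute $O(\log N)$ to each $m_i(w)$, by \eqref{mass}. For the others $u_ku_k^*\le2K$, so \eqref{rip} bounds $\sum_{i\in S}|u_k(i)|^2$. Hence
\[
\sum_{i\in S}m_i(w)\lesssim(n_*+|S|\log N)(1+m(w)).
\]
For $S=S(w)$, the term containing $|S|$ can be absorbed into the left side.

For (c), we have $|Y|\le K$, so
\[
\sum_{j\in S}|Y_{ij}|^2\le\|K_{SS}\|K_{ii}\lesssim(n_*+|S|\log N)\,n_*/N^2 .
\]
Take $S=\{j:|Y_{ij}|^2>Ln/N^2\}$ and absorb in the same way.
\end{proof}

\subsection{Dependence on one entry}
We first switch off the observables near dense clusters of eigenvalues. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define
\[
F_r:=\int_0^n\chi\Big(\frac{m(y+\ii)}{L^2}\Big)\cO_r(\theta_yX_N)\,dy,\qquad F:=n\,\psi\Big(\frac{F_1}n,\dots,\frac{F_q}n\Big).
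\]
On the event of Lemma \ref{le:flat} we have $\int_0^nm(y+\ii)\,dy\le Ln$, so $|F-n\Psi(\cP_N)|\lesssim n/L$. Both quantities are always $O(n)$. Therefore
\begin{equation}\label{cutoff}
\fp(H)=n^{-1}\log\E e^F+o(1).
\end{equation}

Fix $i\le j$ and freeze all entries except $\xi=W_{ij}$. We regard $\xi$ as a point of $\R^\beta$, or of $\R$ if $i=j$, and write $\nabla$ for the gradient in $\xi$. Let $\Gamma_{ij}$ be the set of integers $y\in[0,n]$ such that $m(y+\ii)\le5L^2$ when $\xi=0$. Put
\[
b_y:=\frac{m_i(y+\ii)\,m_j(y+\ii)}N,\qquad B_{ij}:=\sum_{y\in\Gamma_{ij}}b_y,\qquad\kappa_{ij}:=|\nabla F|+\sqrt{B_{ij}} .
\]

\begin{lemma}\label{le:der}
For all $\xi$ we have $|\nabla^ke^F|\lesssim\kappa_{ij}^k\,e^F$ for $k=1,2,3$, and the locally Lipschitz function $\kappa_{ij}$ satisfies $|\nabla\kappa_{ij}|\lesssim\kappa_{ij}^2$. Moreover, $m(y+\ii)\le6L^2$ for all $y\in\Gamma_{ij}$ and all $\xi$.
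\end{lemma}

\begin{proof}
Let $f_0(x)=(1+x^2)^{-1/2}$, so that $m(y+\ii)=\tr f_0(\mathsf H-y)$. Changing $\xi$ is a perturbation of rank at most two, so it changes $m(y+\ii)$ by at most $4$. Moving $y$ by at most $1$ changes $m$ and each $m_i$ by a factor of at most $e^{1/2}$. This proves the last assertion. It also shows that, for every $\xi$, the integrand of $F_r$ and its derivatives vanish on $[y,y+1]$ unless the integer $y$ belongs to $\Gamma_{ij}$.

Let $f$ be $f_0$ or a function in $C_c^\infty(\R)$. There is a complex measure $\nu$ on $\mathbb C\setminus\R$ such that
\[
f'(x)=\int\frac{d\nu(\zeta)}{x-\zeta},\qquad\int M(\zeta)^3\,d|\nu|(\zeta)<\infty,\qquad M(\zeta):=\sup_{x\in\R}\frac{\sqrt{1+x^2}}{|x-\zeta|}\ge1 .
\]
For compactly supported $f$ this is the Helffer--Sj\"ostrand formula with an extension of order three. For $f_0$ it is Cauchy's formula on the curves $|\im\zeta|=(1+|\re\zeta|)/4$.

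The $k$-th derivative of $\tr f(\mathsf H-y)$ in $\xi$ is therefore a constant times
\[
N^{k/2}\int\tr\big[\big((\mathsf H-y-\zeta)^{-1}V\big)^k\big]\,d\nu(\zeta),
\]
where $V$ is a bounded matrix supported on the positions $(i,j)$ and $(j,i)$. By Cauchy--Schwarz,
\[
|(\mathsf H-y-\zeta)^{-1}_{ab}|\le M(\zeta)\sqrt{m_a(y+\ii)\,m_b(y+\ii)}\,/N .
\]
In each term of the trace, the indices $i$ and $j$ occur $k$ times each. So the $k$-th derivative is $O(b_y^{k/2})$, and the same holds for the integrand of $F_r$. Hence $|\nabla^kF_r|\lesssim\sum_{y\in\Gamma_{ij}}b_y^{k/2}$ for $k\le3$. The chain rule and H\"older's inequality, with $|\Gamma_{ij}|\le n+1$, give
\[
|\nabla^2F|\lesssim B_{ij},\qquad|\nabla^3F|\lesssim\sum_{y\in\Gamma_{ij}}b_y^{3/2}\le B_{ij}^{3/2}.
\]
This proves the bounds on $\nabla^ke^F$.

Finally, $m_i(y+\ii)=Nf_0(\mathsf H-y)_{ii}$ and $|f_0(x)-f_0(x')|\le|x-x'|f_0(x)f_0(x')$. The divided difference formula for the derivative of a matrix function, and Cauchy--Schwarz, give $|\nabla m_i|\lesssim m_i\sqrt{b_y}$. The same holds for $m_j$. Thus $|\nabla B_{ij}|\lesssim B_{ij}^{3/2}$, and $|\nabla\kappa_{ij}|\lesssim B_{ij}\le\kappa_{ij}^2$.
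\end{proof}

\subsection{Proof of Proposition \ref{prop:cont}}
Put $\Phi=e^F$. The family $H_t$ has the marginals of an Ornstein--Uhlenbeck process, so
\[
\frac d{dt}\E\Phi(H_t)=\sum_{i\le j}\E\,\cL_{ij}\Phi(H_t).
\]
Here $\cL_{ij}=\frac1{2\beta}\Delta-\frac12\xi\cdot\nabla$ for $i<j$, and $\cL_{ii}=\frac1\beta\Delta-\frac12\xi\cdot\nabla$. We will prove that, for every Wigner matrix,
\begin{equation}\label{gen}
\Big|\sum_{i\le j}\E\,\cL_{ij}\Phi\Big|\prec Nn\sqrt{n/N}\;\E\Phi .
\end{equation}
Integrating in $t$ and using \eqref{cutoff} then gives $|\fp(H_t)-\fp(H)|\le o(1)+(\log N)^{C_0}T\sqrt{n/N}$. This tends to zero because $T\le(N/n)^{1/4}$.

Fix $i<j$, write $\kappa=\kappa_{ij}$ and $D=\log N$, and let $\E_\xi$ denote integration over $\xi=W_{ij}$ alone. If $\Gamma_{ij}$ is empty, then $\Phi$ does not depend on $\xi$. Otherwise $1/\kappa$ is Lipschitz in $\xi$ by Lemma \ref{le:der}. We distinguish two cases, with $c_1$ a small constant.

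Suppose that $\kappa(0)\le c_1/D$. On $|\xi|\le D$ we then have $\kappa(\xi)\asymp\kappa(0)$ and $\Phi(\xi)\asymp\Phi(0)$. Taylor's formula gives
\[
\cL_{ij}\Phi(\xi)=\frac1{2\beta}\Delta\Phi(0)-\frac12\xi\cdot\nabla\Phi(0)-\frac12\xi\cdot\nabla^2\Phi(0)\xi+O\big((1+|\xi|^3)\kappa(0)^3\Phi(0)\big).
\]
The explicit terms have mean zero, because $\xi$ is centered with covariance $\beta^{-1}\mathrm{Id}$. Restricting their integral to $|\xi|\le D$ changes it by $O(N^{-10}\Phi(0))$.

Suppose instead that $\kappa(0)>c_1/D$. Then $\kappa\gtrsim1/D$ on $|\xi|\le D$, and there
\[
|\cL_{ij}\Phi|\lesssim(\kappa^2+D\kappa)\Phi\prec\min(\kappa^2,\kappa^3)\,\Phi .
\]
On $|\xi|>D$ we use $|\cL_{ij}\Phi|\lesssim(\kappa^2+|\xi|^2)\Phi$. In both cases we obtain
\[
|\E_\xi\cL_{ij}\Phi|\prec\E_\xi\Big[\Phi\Big(\min(\kappa^2,\kappa^3)+(\kappa^2+|\xi|^2)\one(|\xi|>D)+N^{-10}\Big)\Big].
\]
For the diagonal entries we use only $|\cL_{ii}\Phi|\lesssim(\kappa_{ii}^2+|W_{ii}|\kappa_{ii})\Phi$. Thus the left side of \eqref{gen} is $\prec\E[\Phi\,\Xi]$, where
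\[
\Xi:=1+\sum_{i<j}\Big(\min(\kappa_{ij}^2,\kappa_{ij}^3)+(\kappa_{ij}^2+|W_{ij}|^2)\one(|W_{ij}|>D)\Big)+\sum_i\big(\kappa_{ii}^2+|W_{ii}|\kappa_{ii}\big).
\]

Let $\mathcal G$ be the event that Lemma \ref{le:flat} applies and that
\begin{equation}\label{big}
\sum_{i\le j}|W_{ij}|^2\one(|W_{ij}|>D)\le n\log N .
\end{equation}
Each summand $\zeta$ in \eqref{big} satisfies $\E e^{c_0\zeta/2}\le1+e^{-cD^2}$. Hence $\Pb(\mathcal G^c)\le e^{-cn\log N}$. Since $|F|\lesssim n$ and $\E\Xi^2\le N^C$, the contribution of $\mathcal G^c$ to $\E[\Phi\Xi]$ is $o(\E\Phi)$.

We claim that on $\mathcal G$ there are numbers $\zeta_{ij}\ge0$ such that
\begin{equation}\label{split}
\kappa_{ij}^2\prec\frac nN+\zeta_{ij},\qquad\sum_{i,j}\zeta_{ij}\prec n^2,\qquad\kappa_{ii}^2\prec\frac{n^2}N .
\end{equation}
First, $|\nabla F|\lesssim\sqrt N\,|Y_{ij}|$, where $Y=\sum_k\varphi_ku_ku_k^*$ and
\[
|\varphi_k|=\Big|\frac{\partial F}{\partial x_k}\Big|\lesssim\int_0^n\frac{dy}{1+(x_k-y)^2}\lesssim\frac{n^2}{n^2+x_k^2}.
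\]
So Lemma \ref{le:flat}(c) gives the three bounds for the part $|\nabla F|^2$ of $\kappa_{ij}^2$.

Next consider $B_{ij}$, which involves only points with $m(y+\ii)\le6L^2$. If neither $i$ nor $j$ lies in $S(y+\ii)$, then $b_y\prec1/N$, and such terms add up to $\prec n/N$. By Lemma \ref{le:flat}(b), for each such $y$ the remaining terms satisfy
\[
\sum_{i,j}b_y\,\one\big(\{i,j\}\cap S(y+\ii)\ne\emptyset\big)\le2\,m(y+\ii)\sum_{i\in S(y+\ii)}m_i(y+\ii)\prec n .
\]
Summing over $y$ gives $\prec n^2$. Finally, $B_{ii}\le N^{-1}(\sum_ym_i(y+\ii))^2\prec n^2/N$ by Lemma \ref{le:flat}(a). This proves \eqref{split}.

It follows that $\min(\kappa_{ij}^2,\kappa_{ij}^3)\prec(n/N)^{3/2}+\zeta_{ij}$. By \eqref{big}, at most $n$ entries exceed $D$ in modulus, and $\sum_i|W_{ii}|\prec N$. On $\mathcal G$ we therefore have
\[
\Xi\prec N^2(n/N)^{3/2}+n^2+n\sqrt N\lesssim Nn\sqrt{n/N}.
\]
This proves \eqref{gen} and the proposition. \qed

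\section{Relaxation to the log-gas}\label{se:relax}
We now show that a Gaussian component of variance of order $T/N$ erases the dependence on the initial matrix.

\begin{proposition}\label{prop:relax}
Let $H$ be in setting \emph{(W)} and have almost surely simple spectrum. Let $H'$ be in setting \emph{(G)}, with its own dimension $N'$ and the same $n$. Then
\[
\fp(H_t)-\fp(H')\to0\qquad\text{for }t=\log\big(1+T/(N\rho^2)\big).
\]
\end{proposition}

The proof uses three lemmas. The first controls the density, the second is a pathwise contraction for the gaps, and the third passes from gaps to empirical fields.

\subsection{The density in most of the window}
\begin{lemma}\label{le:dens}
In either setting the following hold.
\begin{enumerate}
\item[(a)] For each fixed $a>0$, the variable $X_N([0,an])-an$ is negligible. With overwhelming probability, $\sum_kn^2/(n^2+x_k^2)\lesssim n$ and $m(\ii n)\le L$.
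\item[(b)] Let $(\log N)^{200}\le R\le n^{1/2}$. Then
\[
\sup\sum_j\big(|J_j|-X_N(J_j)\big)_+
\]
is negligible, where the supremum is over all families of at most $2n/R$ disjoint open intervals $J_j\subset[-n,2n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fD=\fD(H)\in[0,4]$, and let $\Q$ have density proportional to $e^{\fD\,n\log N}$ with respect to $\Pb$. Nonnegativity of relative entropy gives $\log\E e^{\fD\,n\log N}\le n\log N\cdot\E_\Q\fD$. By Markov's inequality,
\begin{equation}\label{tilt}
\text{if }\fD\to0\text{ in }\Q\text{-probability, then }n\fD\text{ is negligible under }\Pb .
\end{equation}

(a) Fix $w$ with $\im w>0$ and take $\fD=\min(1,|s_N-s|(z_{nw}))$. Removing a row and column changes $s_N(z_{nw})$ by $O(1/n)$. So $\Q$ is a $b$-tilt with $b=O(\log N)$, in the terminology of the Appendix. Lemma \ref{le:law} verifies the hypothesis of \eqref{tilt}.

Now $\im s_N(z_{nw})/(\pi\rho)$ is the Poisson integral at $w$ of the measure $n^{-1}\sum_k\delta_{x_k/n}$, and $\im s(z_{nw})\to\pi\rho$. If the Poisson integrals of positive measures tend to $1$ on a countable dense set, the measures converge vaguely to Lebesgue measure. Hence, for any prescribed accuracy, finitely many points $w$ suffice to control the mass of $[0,a]$. This proves the first assertion, and $w=\ii$ gives the second. The bound on $m(\ii n)$ is Lemma \ref{le:flat}(a) in setting (W). In setting (G) it follows from $m(\ii n)\le N/n$.

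(b) Put $\ell=R^{1/3}$ and $\delta=\ell^{-1/3}$. Fix an offset $a\in[0,\ell)$, let $\Gamma$ be the set of points $w=y+\ii\ell$ with $y\in(a+\ell\mathbb Z)\cap[-n,2n]$, and take
\[
\fD=\frac\ell n\sum_{w\in\Gamma}\min\big(1,|s_N-s|(z_w)\big).
\]
By interlacing, $\Q$ is a $b$-tilt with $b\lesssim n(\log N)/\ell$. We show that $\fD\to0$ in $\Q$-probability.

In setting (W), Lemma \ref{le:flat} holds with $\Q$-probability tending to one, since $d\Q/d\Pb\le e^{4n\log N}$. In setting (G), the eigenvectors are still Haar distributed under $\Q$. So with probability tending to one, $\max_{i,k}N|u_k(i)|^2\lesssim\log N$, and all the sets $S(w)$ are empty. In that setting $\sum_{w\in\Gamma}m(w)\lesssim N(\log N)/\ell\le Ln/\ell$ holds deterministically. In both settings, then, $\Gamma_0=\{w\in\Gamma:m(w)\le L^2\}$ omits at most $n/(L\ell)$ points of $\Gamma$.

Let $h_i$ be the $i$-th column of $H$ without its diagonal entry, and put
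\[
Z_i(w)=h_i^*G^{(i)}(z_w)h_i-s_N^{(i)}(z_w),\qquad\Gamma_i=\{w\in\Gamma:m^{(i)}(w)\le2L^2\}.
\]
The set $\Gamma_i$ depends only on $H^{(i)}$, and it contains $\Gamma_0$ by interlacing. For $\sigma_w\in\{\pm1,\pm\ii\}$, the matrix $M=N^{-1}\sum_{w\in\Gamma_i}\sigma_wG^{(i)}(z_w)$ satisfies
\[
\|M\|\lesssim\frac{\log N}\ell,\qquad\|M\|_{\rm HS}^2\le\|M\|\tr|M|\lesssim\frac{L^2n\log N}{\ell^2}.
\]
Apply \eqref{hw} and take a union bound over the $\sigma_w$. This gives
\[
\Pb\Big(\sum_{w\in\Gamma_i}|Z_i(w)|>\frac{\delta n}\ell\ \Big|\ H^{(i)}\Big)\le C\,4^{4n/\ell}\exp\Big(-\frac{c\,\delta^2n}{L^2\log N}\Big).
\]
Also $\Pb(|H_{ii}|>\delta)\le2e^{-c\delta^2N}$. Since $\delta^2\ell\ge(\log N)^{22}$, both bounds tend to zero even after multiplication by $Ne^b$. So with $\Q$-probability tending to one, neither event occurs for any $i$.

Schur's formula at $z=z_w$ gives
\[
1+(z+s_N)G_{ii}=\big(H_{ii}-Z_i(w)+O(1/\ell)\big)G_{ii}.
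\]
Let $w\in\Gamma_0$. If $i\notin S(w)$, then $|G_{ii}|\lesssim L^3$, and we use the right side. If $i\in S(w)$, the left side is $\prec m_i(w)$, and we use Lemma \ref{le:flat}(b). Averaging over $i$ and $w$ yields
\[
\frac\ell n\sum_{w\in\Gamma_0}|1+z_ws_N(z_w)+s_N(z_w)^2|\lesssim L^3\delta+L^{C_0}\frac nN,
\]
where the last term is absent in setting (G). The right side tends to zero. By the stability bound \eqref{stab}, $\fD\to0$ in $\Q$-probability.

Thus $n\fD$ is negligible, uniformly in the offset $a$. By Fubini's theorem and Markov's inequality, so is its average over $a$. Put
\[
\varrho(y)=\frac1\pi\sum_k\frac\ell{(x_k-y)^2+\ell^2}=\frac{\im s_N(z_{y+\ii\ell})}{\pi\rho}.
\]
We have shown that $\int_{-n}^{2n}(1-\varrho)_+\,dy$ is negligible.

Let $\tilde\varrho(y)$ be the same sum restricted to $|x_k-y|<\ell^2$. By (a), with overwhelming probability,
\[
\int_{-n}^{2n}(\varrho-\tilde\varrho)\,dy\lesssim\frac1\ell\sum_k\frac{n^2}{n^2+x_k^2}\lesssim\frac n\ell .
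\]
For an interval $J$, the integral of $\tilde\varrho$ over the points of $J$ at distance at least $\ell^2$ from its ends is at most $X_N(J)$. Hence
\[
|J|-X_N(J)\le2\ell^2+\int_J(1-\tilde\varrho)_+\,dy .
\]
Summing over the intervals proves (b), because $\ell^2\cdot n/R=o(n)$.
\end{proof}

\subsection{Contraction of the gaps}
In microscopic units, Dyson Brownian motion is the system
\begin{equation}\label{dbm}
dx_i=\sqrt{2/\beta}\,dB_i+\sum_{j\ne i}\frac{d\tau}{x_i-x_j}.
\end{equation}
From distinct initial points it has a unique strong solution, and the particles never collide. Its law at time $\tau$ is that of the spectrum of $\diag(x(0))+\mathsf X_\tau$, where $\mathsf X_\tau$ is a GOE or GUE matrix with off-diagonal variance $\tau$ \cite[Section 4.3.1]{AGZ}.

Let $R$ divide $n$. For increasing sequences $x,x'$ labelled by $0,\dots,n$, write $g_i=x_{i+1}-x_i$ and $g_i'=x'_{i+1}-x'_i$, and define
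\[
d(x,x'):=\sum_{i=0}^{n-1}|g_i-g_i'|,\qquad\Irr(x):=\sum_{k=0}^{n/R-1}|x_{(k+1)R}-x_{kR}-R| .
\]

\begin{lemma}\label{le:contr}
The following hold path by path.
\begin{enumerate}
\item[(a)] Let $x,x'$ solve \eqref{dbm} with particles $0,\dots,n$ and the same Brownian motions. Suppose that $\Irr(x(\tau))+\Irr(x'(\tau))\le\epsilon n$ for a set of times in $[0,T]$ of measure at least $T/2$. Then
\[
d(x(T),x'(T))\le3\epsilon n+CR\sqrt{n\,d(x(0),x'(0))/T}.
\]
\item[(b)] Let $x'$ solve \eqref{dbm} with particles $0,\dots,n$ and any number of further particles on either side. Let $x$ solve \eqref{dbm} with particles $0,\dots,n$ only, and with the same initial positions and Brownian motions for these labels. Then $g_i\ge g_i'$ at all times, and consequently $d(x,x')=(x_n-x_0)-(x_n'-x_0')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The difference $v=x-x'$ is continuously differentiable and satisfies
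\[
\dot v_i=\sum_{j\ne i}a_{ij}(v_j-v_i),\qquad a_{ij}=\frac1{(x_i-x_j)(x_i'-x_j')}>0 .
\]
Put $e_i=v_{i+1}-v_i=g_i-g_i'$. Writing $v_j=v_0+\sum_ke_k\one(j>k)$, we find $\dot e_i=\sum_kM_{ik}e_k$, with
\[
M_{ik}=\sum_{l>k}(a_{i+1,l}-a_{il})\quad(i<k),\qquad M_{ik}=\sum_{l\le k}(a_{il}-a_{i+1,l})\quad(i>k).
\]
All these summands are positive, because $a_{il}$ increases as $i$ approaches $l$. The column sums telescope:
\[
\sum_iM_{ik}=-\sum_{l\le k}a_{nl}-\sum_{l>k}a_{0l}\le0 .
\]
Consequently, for almost every $\tau$,
\begin{equation}\label{diss}
\frac d{d\tau}\sum_i|e_i|\le-\mathcal D,\qquad\mathcal D:=2\sum_{i,k:\ e_ie_k<0}M_{ik}|e_k|\ge0 .
\end{equation}

Divide the gaps into blocks of $R$ consecutive gaps. Call a block \emph{short} if its length is at most $2R$ in both $x$ and $x'$. Let $i\ne k$ lie in one short block. Keep only the summand $l=k+1$ in $M_{ik}$ if $i<k$, or $l=k$ if $i>k$. For suitable distances $p,p'>0$ with $p+g_i\le2R$ and $p'+g_i'\le2R$, this gives
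\[
M_{ik}\ge\frac1{pp'}-\frac1{(p+g_i)(p'+g_i')}\ge\frac{g_i/p+g_i'/p'}{(p+g_i)(p'+g_i')}\ge\frac{g_i+g_i'}{(2R)^3}\ge\frac{|e_i|}{(2R)^3}.
\]
Let $U^+$ and $U^-$ be the sums of the positive and negative parts of $e_i$ over a block. We have shown that
\[
\mathcal D\ge\frac1{2R^3}\sum_{\rm short}U^+U^- .
\]
On a short block, use
\[
\sum|e_i|=|U^+-U^-|+2\min(U^+,U^-)\le|U^+-U^-|+2\sqrt{U^+U^-},
\]
and note that $U^+-U^-$ is the difference of the two block lengths. On any other block, $\sum|e_i|$ is at most the sum of the two lengths. This is at most three times the block's contribution to $\Irr(x)+\Irr(x')$. By Cauchy--Schwarz over the $n/R$ blocks,
\[
d(x,x')\le3\big(\Irr(x)+\Irr(x')\big)+CR\sqrt{n\mathcal D}.
\]
By \eqref{diss}, $\int_0^T\mathcal D\,d\tau\le d(x(0),x'(0))$. So at one of the times in the hypothesis, $\mathcal D\le2d(x(0),x'(0))/T$. Since $d(x,x')$ is nonincreasing, (a) follows.

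(b) The equation for $v_i$, $0\le i\le n$, now has the additional term $-\sum_{j\notin\{0,\dots,n\}}(x_i'-x_j')^{-1}$, which increases with $i$. Hence $\dot e$ equals $Me$ plus a nonnegative vector, and $e(0)=0$. The off-diagonal entries of $M$ are nonnegative, so $e\ge0$.
\end{proof}

\begin{lemma}\label{le:field}
Let $x_0<\dots<x_n$ and $x_0'<\dots<x_n'$ be consecutive points of simple configurations $X$ and $X'$. Suppose that $d(x,x')$, $|x_0|$, $|x_0'|$, $|x_n-n|$ and $|x_n'-n|$ are all at most $\delta n$, where $1/n\le\delta\le1$. Then, for every local observable $\cO$,
\[
\Big|\int_0^n\cO(\theta_yX)\,dy-\int_0^n\cO(\theta_yX')\,dy\Big|\le C_\cO\sqrt\delta\,n .
\]
\end{lemma}

\begin{proof}
Let $\cO$ depend only on the points in $[-r,r]$. At a cost $O(\delta n)$, change the ranges of integration to $[x_0,x_n]$ and $[x_0',x_n']$.

Read the gaps from left to right. Mark a gap whenever the sum of $|g_i-g_i'|$ since the previous mark exceeds $\sqrt\delta$. At most $\sqrt\delta\,n$ gaps are marked, and they divide the points into groups. In each group there is a number $a$ such that $|x_i'-x_i-a|\le\sqrt\delta$ for all its points. If $y$ lies between the ends of a group, at distance at least $r+2$ from both, then
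\[
|\cO(\theta_yX)-\cO(\theta_{y+a}X')|\lesssim\sqrt\delta\ \#\{0\le i\le n:|x_i-y|\le r+1\}.
\]
These errors integrate to $O(\sqrt\delta\,n)$.

Inside a marked gap, at distance more than $r$ from its ends, the integrand is $\cO(\emptyset)$ for either configuration. The total lengths of the marked gaps in $X$ and $X'$ differ by at most $\delta n$. What remains of each range of integration has measure $O(\sqrt\delta\,n)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:relax}}
Let $R=\lfloor T^{2/5}\rfloor$. Changing $n$ by less than $R$ changes $\fp$ by $o(1)$, so we may assume that $R$ divides $n$. For $A$ large, Lemma \ref{le:dens}(b) applies with this $R$ in both dimensions $N$ and $N'\le N$.

Take $H$ and $H'$ independent. Let $x(\tau)$ solve \eqref{dbm} with $N$ particles, started from the eigenvalues of $\mathsf H$. Relabel the particles so that $x_0(0)$ is the smallest nonnegative eigenvalue. Define $x'(\tau)$ in the same way from $H'$. By Lemma \ref{le:dens}(a), with overwhelming probability the labels $0,\dots,n$ all occur, and $x_0(0)$, $x_n(0)-n$ and their primed versions are negligible.

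Given the initial data, use the same Brownian motions for the labels $0,\dots,n$ in both systems. Let $\hat x$ and $\hat x'$ be the systems consisting of these $n+1$ particles alone, with the same initial positions and Brownian motions.

Fix $\tau\le T$. Apply Lemma \ref{le:disp} with $r=\epsilon n$ to the particles $0$ and $n$ of each of the four systems. With overwhelming probability its hypothesis holds, because the sum appearing there is $\lesssim m(\ii n)/\epsilon\le L/\epsilon$, while $T\le n^{1/4}$. The failure probability is $O(e^{-c\epsilon^2n^2/T})$. Hence, uniformly in $\tau\le T$,
\begin{equation}\label{ends}
x_0(\tau)\text{ and }x_n(\tau)-n\text{ are negligible, and likewise for }x',\ \hat x,\ \hat x'.
\end{equation}
By Lemma \ref{le:contr}(b),
\begin{equation}\label{loc}
d(x(\tau),\hat x(\tau))\text{ and }d(x'(\tau),\hat x'(\tau))\text{ are negligible.}
\end{equation}

Put $\sigma=\tau/(N\rho^2)$. The full configuration $x(\tau)$ has the law of the spectrum of
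\[
N\rho\big(\sqrt{1+\sigma}\,H_{\log(1+\sigma)}-E\big).
\]
It is thus obtained from the configuration $X_N$ of the Wigner matrix $H_{\log(1+\sigma)}$ by a dilation by $1+O(T/N)$ and a translation by $O(T)$. The corresponding statement holds for $x'(\tau)$.

Apply Lemma \ref{le:dens}(b) to the intervals $(x_{kR}(\tau),x_{(k+1)R}(\tau))$, each of which contains $R-1$ particles. It shows that $\sum_k(x_{(k+1)R}-x_{kR}-R)_+$ is negligible. The same sum without positive parts equals $x_n-x_0-n$, which is negligible by \eqref{ends}. So $\Irr(x(\tau))$ is negligible, and similarly $\Irr(x'(\tau))$. By \eqref{loc}, so are $\Irr(\hat x(\tau))$ and $\Irr(\hat x'(\tau))$.

These bounds are uniform in $\tau$. By Fubini's theorem and Markov's inequality, the hypothesis of Lemma \ref{le:contr}(a) holds for $\hat x,\hat x'$ with overwhelming probability, for every $\epsilon>0$. Also $d(\hat x(0),\hat x'(0))\le3n$ with overwhelming probability, and $R/\sqrt T\to0$. Therefore $d(\hat x(T),\hat x'(T))$ is negligible. By \eqref{loc}, so is $d(x(T),x'(T))$.

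Undo the dilations and translations at time $T$. This changes the distance $d$ and the endpoints by negligible amounts. It produces a coupling of the spectra of $H_t$ and $H'$, since the Gaussian ensemble is invariant under the flow. By Lemma \ref{le:field}, the difference of the two values of $n\Psi(\cP_N)$ is negligible in this coupling. Since $\Psi$ is bounded, $\fp(H_t)-\fp(H')\to0$. \qed

\section{The large deviation principle}\label{se:proof}
We first evaluate $\fp$ for a suitable Gaussian reference. Put $\fp_*=\sup_P(\Psi(P)-I_\beta(P))$.

\begin{lemma}\label{le:ref}
There are dimensions $N'=N'(n)$ in setting \emph{(G)} for which $\fp(H')\to\fp_*$.
\end{lemma}

\begin{proof}
Fix $a\in(0,1)$, let $\mu_a=\int_0^a\rho_{\rm sc}$, and take $N'=\lfloor n/(\rho_{\rm sc}(0)a)\rfloor$. The field
\[
\cP^a:=\frac1{\mu_a}\int_0^a\rho_{\rm sc}(x)\,\delta_{X_{N',x}}\,dx
\]
is a continuous function of the tagged field of Theorem \ref{th:LS}, because the law of the tag is fixed and has no atoms. By the contraction principle, it satisfies a large deviation principle at speed $N'$.

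The rate function is $\mu_aI_\beta$. Indeed, Jensen's inequality shows that it is at least this large. Equality is attained by taking $\bar P^x=P$ on $[0,a]$ and $\bar P^x=\Sine$ elsewhere. Since $N'\mu_a=n(1+O(a^2)+o(1))$, Varadhan's lemma gives
\[
\limsup_{n\to\infty}\Big|\frac1n\log\E e^{n\Psi(\cP^a)}-\fp_*\Big|\lesssim a^2 .
\]
For $x\in[0,a]$ and $y=N'\rho_{\rm sc}(0)x$, the configurations $X_{N',x}$ and $\theta_yX_{N'}$ differ by a dilation by $1+O(a^2)$. There are only $N'$ points in all. So for each local observable, deterministically,
\[
|\cP^a(\cO)-\cP_{N'}(\cO)|\lesssim a^2N'/n+o(1)\lesssim a+o(1).
\]
Thus $\limsup_n|\fp(H')-\fp_*|\lesssim a$. Now let $a\to0$ sufficiently slowly with $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The matrix $H_{1/N}$ is a Wigner matrix with almost surely simple spectrum. With $t$ as in Proposition \ref{prop:relax}, we combine Propositions \ref{prop:cont} and \ref{prop:relax} with Lemma \ref{le:ref} to get
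\[
\fp(H)=\fp(H_{1/N+t})+o(1)=\fp(H')+o(1)=\fp_*+o(1).
\]
Hence, for every test functional,
\begin{equation}\label{laplace}
\lim_{N\to\infty}\frac1n\log\E e^{n\Psi(\cP_N)}=\sup_P\big(\Psi(P)-I_\beta(P)\big).
\end{equation}
A countable family of local observables determines convergence of point processes. So every point process has a base of neighbourhoods defined by finitely many conditions on the numbers $P(\cO_r)$.

Let $U$ be open, let $P\in U$, and let $I_\beta(P)<\alpha<\infty$. Choose a test functional with $-\alpha\le\Psi\le0$, $\Psi(P)=0$ and $\Psi=-\alpha$ outside $U$. Then $\E e^{n\Psi(\cP_N)}\le\Pb(\cP_N\in U)+e^{-\alpha n}$, and \eqref{laplace} gives the lower bound.

Let $\mathcal C$ be closed and $0\le\alpha<\inf_{\mathcal C}I_\beta$. The set $\{I_\beta\le\alpha\}$ is compact and disjoint from $\mathcal C$. A finite cover by basic neighbourhoods gives a test functional with $-\alpha\le\Psi\le0$ that equals $-\alpha$ on this set and $0$ on $\mathcal C$. Then $\Pb(\cP_N\in\mathcal C)\le\E e^{n\Psi(\cP_N)}$ and $\sup(\Psi-I_\beta)\le-\alpha$. This gives the upper bound.
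\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from Varadhan's lemma and from the fact that a good rate function is bounded away from zero on closed sets that avoid its zeros.

For (ii), let $\cO_a(X)$ be the number of distinct points $x\in[0,1)$ of $X$ with $X((x,x+a])=0$. Then $0\le\cO_a\le1+1/a$, and the proportion in (ii) equals $\cP_N(\cO_a)+O(1/n)$. If $I_\beta(P)<\infty$, then $P$ has finite specific entropy, so its restriction to each bounded interval is absolutely continuous with respect to the Poisson process. Hence $\cO_a$ is continuous $P$-almost everywhere, and the map $P'\mapsto P'(\cO_a)$ is continuous at $P$. Continuity at the points of finite rate suffices for the contraction principle \cite[Section 4.2.1]{DZ}. The rate function is $v\mapsto\inf\{I_\beta(P):P(\cO_a)=v\}$.
\end{proof}

\appendix
\section{Concentration and resolvent estimates}
Let $\xi$ have independent, centered, real or complex coordinates, with $\E|\xi_j|^2=1$ and uniformly bounded sub-Gaussian norms. The Hanson--Wright inequality \cite{RV} states that, for any deterministic matrix $M$,
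\begin{equation}\label{hw}
\Pb\big(|\xi^*M\xi-\tr M|>v\big)\le C\exp\Big(-c\min\Big(\frac{v^2}{\|M\|_{\rm HS}^2},\frac v{\|M\|}\Big)\Big).
\end{equation}
The real and imaginary parts of a coordinate need not be independent. To see this, treat the diagonal terms by Bernstein's inequality. The off-diagonal part is the average, over all subsets $J$, of $4\sum_{j\in J,\,k\notin J}M_{jk}\bar\xi_j\xi_k$. Each such sum splits into boundedly many bilinear forms in independent real vectors. Apply the real inequality to these in its moment form, and use Minkowski's inequality.

Let $M=G^{(S)}(z)/N$ or $M=\im G^{(S)}(z)/N$, and let $\xi$ be independent of $H^{(S)}$. Then $\|M\|\le1/(N\im z)$ and $\|M\|_{\rm HS}^2\le\im s_N^{(S)}/(N\im z)$. So for $0<\epsilon\le1$,
\begin{equation}\label{hw2}
\Pb\big(|\xi^*M\xi-\tr M|>\epsilon(1+\im s_N^{(S)})\ \big|\ H^{(S)}\big)\le Ce^{-c\epsilon^2N\im z}.
\end{equation}

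Let $\Omega_r=\{z:|\re z-E|\le(2-|E|)/2,\ r\le\im z\le1\}$. On $\Omega_r$ we have $\im s\ge c$. Since $1+zs_N+s_N^2=(s_N-s)(s_N+s+z)$ and $\im(s_N+s+z)\ge\im s$, it follows that
\begin{equation}\label{stab}
|s_N-s|\lesssim|1+zs_N+s_N^2|\qquad\text{on }\Omega_r .
\end{equation}

Call $\Q$ a \emph{$b$-tilt} if $d\Q/d\Pb$ is proportional to $e^F$, where for each $i$ the function $F$ differs by at most $b/2$ from a function of $H^{(i)}$. Given $H^{(i)}$, the $\Q$-law of the $i$-th row then has density at most $e^b$ with respect to its $\Pb$-law. The next lemma is the usual Schur complement proof of the local semicircle law \cite{ESY09}, combined with this observation.

\begin{lemma}\label{le:law}
Let $\Q$ be a $b$-tilt, let $0<r\le1$, and let $\epsilon>0$ be smaller than a suitable constant. With $\Q$-probability at least $1-N^Ce^{b-c\epsilon^2Nr}$,
\[
|s_N(z)-s(z)|\le C\epsilon,\qquad\max_i|G_{ii}(z)|\le2\qquad\text{for all }z\in\Omega_r .
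\]
\end{lemma}

\begin{proof}
We may assume $\epsilon^2Nr\ge1$. We use Schur's formula $G_{ii}^{-1}=H_{ii}-z-h_i^*G^{(i)}h_i$, the bound \eqref{hw2}, the sub-Gaussian tail of $H_{ii}$, and the interlacing bound $|s_N-s_N^{(i)}|\le\pi/(N\im z)$. A union bound over $i$ and a grid of mesh $N^{-10}$ shows that, with the stated probability,
\[
|1+(z+s_N)G_{ii}|\le C\epsilon(1+|s_N|)|G_{ii}|+\epsilon\qquad\text{for all }i\text{ and all }z\in\Omega_r .
\]
At any point where $\max_i|G_{ii}|\le2$, averaging over $i$ and using \eqref{stab} gives $|s_N-s|\le C\epsilon$. This applies on $\im z=1$. At any point where $|s_N-s|\le1/4$, we have $|z+s_N|\ge3/4$, because $|z+s|=1/|s|\ge1$. The display then gives $\max_i|G_{ii}|\le2$, and so $|s_N-s|\le C\epsilon<1/4$. Continuity in $\im z$ completes the proof.
\end{proof}

\begin{lemma}\label{le:disp}
Let $x(\tau)$ solve \eqref{dbm} from deterministic initial data, with any finite number of particles. There is an absolute constant $c>0$ such that
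\[
\tau\sum_j\frac1{r+|x_j(0)-x_i(0)|}\le cr\quad\Longrightarrow\quad\Pb\big(|x_i(\tau)-x_i(0)|>r\big)\le2e^{-cr^2/\tau}.
\]
\end{lemma}

\begin{proof}
Let $\mathsf X$ be the restriction of $\mathsf X_\tau$ to the coordinates $j\le i$, and let $D=\diag(r+x_i(0)-x_j(0))_{j\le i}$. If $\|D^{-1/2}\mathsf XD^{-1/2}\|\le1$, then $\diag(x(0))+\mathsf X_\tau\le x_i(0)+r$ as a quadratic form on these coordinates. By the min-max principle, the eigenvalue with label $i$ is then at most $x_i(0)+r$.

Chevet's inequality \cite[Section 8.7]{Ver} gives
\[
\E\|D^{-1/2}\mathsf XD^{-1/2}\|\le C\sqrt\tau\,\|D^{-1/2}\|\,\|D^{-1/2}\|_{\rm HS}\le C\sqrt{\tau\tr(D^{-1})/r}\le1/2 .
\]
The norm is a $C\sqrt\tau/r$-Lipschitz function of independent standard Gaussian variables. Gaussian concentration gives the upper tail, and the lower tail is symmetric.
\end{proof}

\end{document}
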